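\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\T{\mathbb T}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cP{\mathcal P}
\newcommand\cQ{\mathcal Q}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cU{\mathcal U}
\newcommand\bu{\boldsymbol u}
\newcommand\bv{\boldsymbol v}
\newcommand\bw{\boldsymbol w}
\newcommand\br{\boldsymbol r}
\newcommand{\const}[1]{C_{\mathrm{#1}}}
\newcommand{\norm}[2]{\|#1\|_{#2}}
\newcommand{\tnorm}[2]{|\!|\!|#1|\!|\!|_{#2}}
\newcommand{\inner}[3][]{\langle #2,#3\rangle_{#1}}
\newcommand{\jump}[1]{[\![#1]\!]}
\DeclareMathOperator\osc{osc}
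\DeclareMathOperator\gen{gen}
\DeclareMathOperator\diam{diam}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Instance optimality without quasi-orthogonality]{Instance optimality without quasi-orthogonality,\\ with applications to hybrid and coupled FEM-BEM\\ for full-space transmission problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study adaptive mesh refinement for discretizations that have no orthogonality property. We show that quasi-orthogonality can be deleted from the axioms of adaptivity if the marking step accumulates the indicators of earlier steps. The resulting algorithm needs neither a parameter nor coarsening, and it is instance optimal. Under an additional locality condition, a variant reaches the same accuracy, up to a superalgebraically small term, with polylogarithmically many solves. We apply this to a new explicit hybrid FEM-BEM method which, unlike the Fredkin--Koehler method, is quasi-optimal for the potential itself, and to the classical couplings for nonlinear problems, where we obtain instance optimality of the error without oscillation terms. Counterexamples show that, without quasi-orthogonality, D\"orfler marking may fail to converge and no algorithm has linear complexity in general.
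\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected polytope with Lipschitz boundary $\Gamma$ and outer normal $n$. Our model problem is to find $u$ in $\Omega$ and $u^{\rm ext}$ in $\R^d\setminus\overline\Omega$ with
\begin{subequations}\label{eq:problem}
\begin{alignat}{2}
-\Delta u&=f&\quad&\text{in }\Omega,\\
-\Delta u^{\rm ext}&=0&&\text{in }\R^d\setminus\overline\Omega,\\
u-u^{\rm ext}=g,\qquad\partial_n(u-u^{\rm ext})&=\phi&&\text{on }\Gamma,\\
u^{\rm ext}(x)&=c\log|x|+\mathcal O(|x|^{-1})&&\text{as }|x|\to\infty,
\end{alignat}
\end{subequations}
where $c\in\R$ is free for $d=2$ and zero for $d=3$.

The classical FEM-BEM couplings \cite{JN80,BM83,Cos88a} turn \eqref{eq:problem} into one system with sparse and dense blocks. The hybrid method of Fredkin and Koehler \cite{FK90}, which is common in micromagnetics, only solves two sparse systems and evaluates an integral operator in between. Gantner and Ruggeri \cite{GR24} proved that an adaptive version of it is rate optimal. They point out three limits of the present theory. The hybrid method is near-best for two auxiliary functions, but not necessarily for $u$ \cite[Remark~3.4]{GR24}. For the Johnson--N\'ed\'elec coupling, optimal rates \cite{Fei22} concern an estimator that is not known to be efficient \cite[Remark~4.3]{GR24}. Finally, their proof needs a quasi-orthogonality tailored to the method, because the general result of \cite{Fei22} only covers Galerkin schemes.

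The last point concerns adaptivity as a whole. The optimality theory that grew out of \cite{Ste07,CKNS08} rests on four axioms \cite{CFPP14}: stability, reduction, discrete reliability, and quasi-orthogonality. The first three are a~posteriori estimates on a pair of meshes. The fourth replaces the Pythagoras identity along the whole mesh sequence, and it has been the main obstacle beyond energy minimization. It is now available, in relaxed form, for linear inf-sup stable Galerkin methods in Hilbert spaces \cite{Fei22,Gan26a} and for stable Ritz projections in $W^{1,p}$ \cite{Gan26b}. Other recent work treats large bulk parameters \cite{DS26}, maximum marking for the Poisson problem \cite{Li26}, and estimators that are locally equivalent to residual ones \cite{BDF+26}. Instance optimality, that is, near-best error for each number of elements, was proved for a modified maximum strategy for two-dimensional model problems \cite{DKS16,KS16}, using an energy. To our knowledge, there is no general optimality theorem for the loop
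\[
\mathrm{SOLVE}\ \to\ \mathrm{ESTIMATE}\ \to\ \mathrm{MARK}\ \to\ \mathrm{REFINE}
\]
that does without some form of orthogonality.

In this work, we prove such a theorem. Only MARK is changed. Each element $T$ carries a counter, which is zero when $T$ is created. In the simplest version, step $\ell$ performs
\begin{equation}\label{eq:rule}
c(T)\ \leftarrow\ c(T)+\frac{\eta_\ell(T)^2}{\max_{T'}\eta_\ell(T')^2}
\qquad\text{and marks all $T$ with }c(T)\ge1 .
\end{equation}
Our results are the following.
\begin{itemize}
\item Every discretization that satisfies the first three axioms, with discrete reliability on patches of the refined elements, becomes instance optimal (Theorem~\ref{thm:main} and Corollary~\ref{cor:axioms}). The reduction factor need not be less than one. No linear, Hilbert space, or Galerkin structure is used.
\item If the indicators correlate with local approximation errors, a different scaling in \eqref{eq:rule} gives the same accuracy, up to a superalgebraically small term, with $\mathcal O(\log^4N)$ solves on meshes with $\mathcal O(N)$ elements (Theorem~\ref{thm:fast}).
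\item We construct a hybrid method for \eqref{eq:problem}, again with two sparse solves, that is quasi-optimal for $u$ itself on every shape-regular mesh. The Fredkin--Koehler method has this property on no mesh. The new method is not a Galerkin scheme, and both theorems apply to it (Theorem~\ref{thm:hybrid}).
\item The classical couplings for nonlinear interior problems become instance optimal for the error itself, for all data in the energy spaces and without oscillation terms (Theorem~\ref{thm:coupling}).
\end{itemize}
Two examples delimit these results. Under the first three axioms, D\"orfler marking need not converge, and every algorithm may need almost quadratic work. Thus quasi-orthogonality matters for the number of solves, but it is not needed for optimal meshes.

The counting argument behind \eqref{eq:rule} is an adaptation of the primal--dual charging scheme for covering problems due to Bar-Yehuda and Even \cite{BE81}. The comparison with an overlay goes back to \cite{Ste07}, and subadditive local errors on a tree are taken from \cite{BD04}. The accumulation in \cite{DKS16} is of a different kind, as it runs over refinement closures within one mesh. Optimal meshes can also be obtained by coarsening \cite{BDD04}, which we do not use.

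\subsection{Outline}
Section~\ref{sec:prelim} fixes spaces, operators, and meshes. Section~\ref{sec:hybrid} introduces the hybrid method and proves its error estimates. Section~\ref{sec:adaptive} contains the adaptive algorithm and the main results; its first three subsections only use Section~\ref{sec:meshes}. The proofs follow in Section~\ref{sec:proofs}, and the counterexamples in Section~\ref{sec:examples}.

\subsection{General notation}
The relation $A\lesssim B$ stands for $A\le CB$ with $C$ independent of the mesh and of the data. For a set $\cU$ of elements, we put $\eta(\cU)^2:=\sum_{T\in\cU}\eta(T)^2$ for indicators and oscillations. For the quantities $e$ and $\delta$ below, which already scale like squares, we put $e(\cU):=\sum_{T\in\cU}e(T)$ and $\delta(\cU):=\sum_{T\in\cU}\delta(T)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sobolev spaces}
We write $\norm{\cdot}{\omega}$ and $\inner[\omega]{\cdot}{\cdot}$ for the norm and the scalar product of $L^2(\omega)$, and we use the same brackets for duality pairings. The trace space $H^{1/2}(\Gamma)$ carries the norm $(\norm{v}{\Gamma}^2+|v|_{1/2,\Gamma}^2)^{1/2}$, where
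\[
|v|_{1/2,S}^2:=\int_S\int_S\frac{|v(x)-v(y)|^2}{|x-y|^d}\,{\rm d}x\,{\rm d}y\qquad\text{for }S\subseteq\Gamma .
\]
Its dual is $H^{-1/2}(\Gamma)$. Traces are not indicated in the notation. Harmonic extension is bounded from $H^{1/2}(\Gamma)$ to $H^1(\Omega)$.

\subsection{Integral operators}
Let $G$ be the fundamental solution of $-\Delta$, and let $\widetilde V$ and $\widetilde K$ be the single- and double-layer potentials. Their interior traces are $V$ and $K-1/2$. We use the following facts from \cite{Cos88b,McL00}. The maps $\widetilde V:H^{-1/2}(\Gamma)\to H^1(\Omega)$ and $\widetilde K:H^{1/2}(\Gamma)\to H^1(\Omega)$ are bounded, $V$ is symmetric, and
\begin{equation}\label{eq:green}
\inner[\Gamma]{\chi}{(K+1/2)w}=\inner[\Omega]{\nabla\widetilde V\chi}{\nabla w}
\qquad\text{for }\chi\in H^{-1/2}(\Gamma),\ w\in H^1(\Omega).
\end{equation}
For $f\in L^2(\Omega)$, $g\in H^{1/2}(\Gamma)$, and $\phi\in H^{-1/2}(\Gamma)$, the solution of \eqref{eq:problem} is $G*f+\widetilde V\phi-\widetilde Kg$. In particular,
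\begin{equation}\label{eq:repr}
\inner[\Gamma]{\chi}{u}=\inner[\Omega]{f}{\widetilde V\chi}+\inner[\Gamma]{\chi}{V\phi-(K-1/2)g}
\qquad\text{for }\chi\in H^{-1/2}(\Gamma).
\end{equation}

\subsection{Mesh refinement}\label{sec:meshes}
Let $\cT_0$ be a conforming simplicial mesh of $\Omega$, labeled for newest vertex bisection as in \cite{Ste08}. Repeated bisection generates an infinite binary forest $\cF$ of simplices, and $\gen T$ is the depth of $T$ in $\cF$. Let $\T$ be the set of conforming meshes made of simplices of $\cF$. These meshes are uniformly shape regular. For $\cT_\bullet\in\T$, let $\cB_\bullet\subset\cF$ be the set of proper ancestors of its elements, that is, the simplices that were bisected to obtain $\cT_\bullet$. We set
\[
N_\bullet:=\#\cB_\bullet=\#\cT_\bullet-\#\cT_0,\qquad
\T_N:=\{\cT_\bullet\in\T:N_\bullet\le N\}.
\]
For $\cU\subseteq\cT_\bullet$, let $\cT_\bullet[\cU]$ consist of the elements whose closure meets the closure of an element of $\cU$. The $k$-fold iterate is $\cT_\bullet^k[\cU]$, with $\cT_\bullet^0[\cU]=\cU$. By $\mathtt{refine}(\cT_\bullet,\cM)$ we denote the coarsest refinement in $\T$ in which all elements of $\cM$ are bisected. We need three properties.
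\begin{itemize}
\item[(M1)] Two meshes $\cT_\bullet,\cT_\star\in\T$ have an overlay $\cT_\circ\in\T$ with $\cB_\circ=\cB_\bullet\cup\cB_\star$. In particular, $\cT_\bullet\setminus\cT_\circ=\cT_\bullet\cap\cB_\star$.
\item[(M2)] If $\cT_{j+1}=\mathtt{refine}(\cT_j,\cM_j)$ for $j<\ell$, then $N_\ell\le\const{mesh}\sum_{j<\ell}\#\cM_j$.
\item[(M3)] For fixed $k$ and every $T\in\cF$, the union of the patches $\cT_\bullet^k[T]$ over all $\cT_\bullet\in\T$ with $T\in\cT_\bullet$ contains at most $\const{nb}$ simplices.
\end{itemize}
For (M1) and (M2), see \cite{BDD04,Ste07,CKNS08,Ste08}. To see (M3), put $h_T:=|T|^{1/d}$. By shape regularity, all simplices in the union have size comparable to $h_T$ and distance $\lesssim h_T$ from $T$. They thus belong to boundedly many generations, and simplices of one generation are disjoint.

\subsection{Discrete spaces}
Fix $p\ge1$. Let $\cP^p(\cT_\bullet)$ be the piecewise polynomials of degree at most $p$, let $\cS^p(\cT_\bullet)$ be the continuous ones, and let $\cS^p_0(\cT_\bullet):=\cS^p(\cT_\bullet)\cap H^1_0(\Omega)$. The induced boundary mesh is $\cT_\bullet|_\Gamma$. We write $\varphi_a$ for the basis function of a Lagrange node $a$.

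The Scott--Zhang projection $J_\bullet:H^1(\Omega)\to\cS^p(\cT_\bullet)$ of \cite{SZ90} has the nodal values $(J_\bullet y)(a)=\int_{\sigma_a}\chi_ay$. Here $\sigma_a$ is an element or a face containing $a$, and $\chi_a$ is the dual polynomial on $\sigma_a$, extended by zero. For $a\in\Gamma$, we take a boundary face. Hence $(J_\bullet y)|_\Gamma=J_\bullet^\Gamma(y|_\Gamma)$ with a projection $J_\bullet^\Gamma$ on $\Gamma$. We abbreviate
\[
\tnorm{y}{T}:=h_T^{-1}\norm{y}{T}+\norm{\nabla y}{T}.
\]
The following estimate is essentially due to Veeser \cite{Vee16}.

\begin{lemma}\label{lem:sz}
For $y\in H^1(\Omega)$ and $T\in\cT_\bullet$,
\begin{equation}\label{eq:sz}
\tnorm{y-J_\bullet y}{T}^2\lesssim\sum_{T'\in\cT_\bullet[T]}\ \min_{q\in\cP^p(T')}\norm{\nabla(y-q)}{T'}^2
\le\sum_{T'\in\cT_\bullet[T]}\norm{\nabla y}{T'}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varepsilon^2$ be the middle term. Choose minimizers $q_{T'}$ such that $y-q_{T'}$ has mean zero on $T'$. The Poincar\'e and trace inequalities give $\tnorm{y-q_{T'}}{T'}+h_T^{-1/2}\norm{y-q_{T'}}{\partial T'}\lesssim\varepsilon$. Hence $|q_{T'}-q_{T''}|\lesssim h_T^{1-d/2}\varepsilon$ on a common face of two elements of the patch. For a node $a\in\overline T$ with $\sigma_a\subseteq\overline{T'}$, we likewise get $|(J_\bullet y-q_{T'})(a)|\lesssim h_T^{1-d/2}\varepsilon$. Since $\Omega$ is Lipschitz, $T'$ is joined to $T$ by a chain of elements with common faces containing $a$. Thus $|(J_\bullet y-q_T)(a)|\lesssim h_T^{1-d/2}\varepsilon$ at all nodes of $T$, and scaling gives $\tnorm{J_\bullet y-q_T}{T}\lesssim\varepsilon$.
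\end{proof}

Let $\beta_z\in\cS^1(\cT_\bullet)$ be the hat function of a vertex $z$, with support $\omega_z$. The trace theorem and the product rule show that
\begin{equation}\label{eq:hat}
\norm{\beta_zy}{H^{1/2}(\Gamma)}^2\lesssim\norm{\beta_zy}{H^1(\Omega)}^2\lesssim\sum_{T\subseteq\omega_z}\tnorm{y}{T}^2
\qquad\text{for }y\in H^1(\Omega).
\end{equation}
At any two points of $\Gamma$, at most $2d$ hat functions do not vanish. The Cauchy--Schwarz inequality under the integrals therefore gives, for every set $Z$ of boundary vertices,
\begin{equation}\label{eq:sum}
\Big\|\sum_{z\in Z}\beta_zv\Big\|_{H^{1/2}(\Gamma)}^2\le2d\sum_{z\in Z}\norm{\beta_zv}{H^{1/2}(\Gamma)}^2
\qquad\text{for }v\in H^{1/2}(\Gamma).
\end{equation}
Localizations of this type are due to Faermann \cite{Fae02} and to Carstensen, Maischak, and Stephan \cite{CMS01}.

\section{Hybrid FEM-BEM method}\label{sec:hybrid}

A hybrid method first computes a particular solution of $-\Delta w=f$ and then corrects it by layer potentials. Fredkin and Koehler \cite{FK90} take the solution of a Neumann problem, and Garc\'ia-Cervera and Roma \cite{GCR06} that of a Dirichlet problem. These functions can have singularities that $u$ does not have. We impose no boundary condition and take the discrete particular solution with the smallest residual.

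Throughout this section, $f\in L^2(\Omega)$, $g\in H^{1/2}(\Gamma)$, and $\phi\in H^{-1/2}(\Gamma)$. The constants depend only on $\Omega$, $p$, and shape regularity. For $v\in\cS^p(\cT_\bullet)$, define the weighted residual
\[
\br_\bullet(v):=\big(h_T(f+\Delta v)|_T,\ h_T^{1/2}\jump{\partial_nv}|_{\partial T\cap\Omega}\big)_{T\in\cT_\bullet}
\in\prod_{T\in\cT_\bullet}L^2(T)\times L^2(\partial T\cap\Omega).
\]
Let $\rho_\bullet(v;T)$ be the norm of its $T$-component and $\rho_\bullet(v)$ its norm. Let $D_\bullet$ be the linear part of the affine map $\br_\bullet$. We also set
\begin{gather*}
R_\bullet(v;y):=\inner[\Omega]{f}{y}-\inner[\Omega]{\nabla v}{\nabla y}+\inner[\Gamma]{\partial_nv}{y}\qquad\text{for }y\in H^1(\Omega),\\
\osc_\bullet(T):=h_T\min_{q\in\cP^{p-1}(T)}\norm{f-q}{T},\qquad\osc_\bullet:=\osc_\bullet(\cT_\bullet).
\end{gather*}
Elementwise integration by parts, the usual bubble function argument, and inverse estimates \cite{Ver13} give
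\begin{align}
|R_\bullet(v;y)|&\lesssim\sum_{T\in\cT_\bullet}\rho_\bullet(v;T)\,\tnorm{y}{T},\label{eq:upper}\\
\rho_\bullet(v;T)^2&\lesssim\sum_{T'\in\cT_\bullet[T]}\big(\norm{\nabla(u-v)}{T'}^2+\osc_\bullet(T')^2\big),\label{eq:lower}\\
\|D_\bullet v\|&\lesssim\norm{\nabla v}{\Omega}.\label{eq:inverse}
\end{align}
The discrete particular solutions form the nonempty affine space
\[
\cG_\bullet:=\big\{v\in\cS^p(\cT_\bullet):\inner[\Omega]{\nabla v}{\nabla y}=\inner[\Omega]{f}{y}\text{ for all }y\in\cS^p_0(\cT_\bullet)\big\}.
\]
The method has three steps.
\begin{itemize}
\item[(i)] Find $w_\bullet\in\cG_\bullet$ that minimizes $\rho_\bullet(\cdot)$ over $\cG_\bullet$.
\item[(ii)] With the sum running over the Lagrange nodes on $\Gamma$, put
\begin{align*}
\lambda_\bullet&:=\partial_nw_\bullet-\sum_{a\in\Gamma}R_\bullet(w_\bullet;\varphi_a)\,\chi_a,\\
\psi_\bullet&:=(K+1/2)w_\bullet-(K-1/2)g+V(\phi-\lambda_\bullet).
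\end{align*}
\item[(iii)] Find $u_\bullet\in\cG_\bullet$ with $u_\bullet|_\Gamma=J_\bullet^\Gamma\psi_\bullet$.
\end{itemize}
Step (i) is a finite-dimensional least-squares problem and thus solvable. The functional $v\mapsto\inner{\br_\bullet(w_\bullet)}{D_\bullet v}$ vanishes on the discrete harmonic functions. Hence there is a unique multiplier $\zeta_\bullet\in\cS^p_0(\cT_\bullet)$ with
\begin{equation}\label{eq:multiplier}
\inner{\br_\bullet(w_\bullet)}{D_\bullet v}=\inner[\Omega]{\nabla\zeta_\bullet}{\nabla v}
\qquad\text{for all }v\in\cS^p(\cT_\bullet).
\end{equation}

\begin{remark}
The pair $(w_\bullet,\zeta_\bullet)$ solves a sparse saddle point system of the type used by Burman \cite{Bur13} for ill-posed problems. Two minimizers differ by some $q$ with $D_\bullet q=0$, that is, by a harmonic polynomial. Since $(K+1/2)q=V\partial_nq$, the functions $\psi_\bullet$ and $u_\bullet$ do not depend on the choice. No dense system is solved, and the data need not satisfy a compatibility condition. The price is that the first system is larger than a Neumann problem, and that $V$ is evaluated in addition to $K$. We do not study the conditioning of this system.
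\end{remark}

\begin{lemma}\label{lem:trace}
It holds that $\norm{u-\psi_\bullet}{H^{1/2}(\Gamma)}\lesssim\rho_\bullet(w_\bullet)$.
\end{lemma}

\begin{proof}
Let $\chi\in H^{-1/2}(\Gamma)$ and $y:=\widetilde V\chi\in H^1(\Omega)$. Since $R_\bullet(w_\bullet;\cdot)$ vanishes on $\cS_0^p(\cT_\bullet)$, we have $R_\bullet(w_\bullet;J_\bullet y)=\sum_{a\in\Gamma}R_\bullet(w_\bullet;\varphi_a)\inner[\Gamma]{\chi_a}{y}$. With \eqref{eq:green}, \eqref{eq:repr}, and the symmetry of $V$, this gives
\[
\inner[\Gamma]{\chi}{u-\psi_\bullet}
=\inner[\Omega]{f}{y}-\inner[\Omega]{\nabla w_\bullet}{\nabla y}+\inner[\Gamma]{\lambda_\bullet}{y}
=R_\bullet(w_\bullet;y-J_\bullet y).
\]
By \eqref{eq:upper} and \eqref{eq:sz}, the right-hand side is $\lesssim\rho_\bullet(w_\bullet)\norm{\chi}{H^{-1/2}(\Gamma)}$.
\end{proof}

\subsection{A~posteriori error estimation}
For a boundary vertex $z$, define the seminorm $\mu_z(v):=\norm{\beta_z(v-J_\bullet^\Gamma v)}{H^{1/2}(\Gamma)}$. By \eqref{eq:sum}, and by \eqref{eq:hat} and \eqref{eq:sz} for the harmonic extension of $v$,
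\begin{equation}\label{eq:mu}
\norm{v-J_\bullet^\Gamma v}{H^{1/2}(\Gamma)}^2\lesssim\sum_{z\in\Gamma}\mu_z(v)^2\lesssim\norm{v}{H^{1/2}(\Gamma)}^2 .
\end{equation}
The indicators are
\begin{equation}\label{eq:indicators}
\begin{gathered}
\xi_\bullet(T)^2:=\rho_\bullet(w_\bullet;T)^2+\norm{\nabla\zeta_\bullet}{T}^2+\rho_\bullet(u_\bullet;T)^2+\sum_{z\in\overline T\cap\Gamma}\mu_z(\psi_\bullet)^2,\\
\eta_\bullet(T):=\xi_\bullet(\cT_\bullet^2[T]),\qquad\eta_\bullet:=\eta_\bullet(\cT_\bullet).
\end{gathered}
\end{equation}
We compare them with the total error and with the local best approximation errors
\begin{equation}\label{eq:errors}
\begin{aligned}
E_\bullet^2&:=\norm{u-u_\bullet}{H^1(\Omega)}^2+\osc_\bullet^2,\\
e(T)&:=\min_{q\in\cP^p(T)}\norm{\nabla(u-q)}{T}^2+h_T^2\min_{q\in\cP^{p-1}(T)}\norm{f-q}{T}^2 .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:apost}
It holds that
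\[
\eta_\bullet\lesssim E_\bullet
\qquad\text{and}\qquad
e(\cT_\bullet)\le E_\bullet^2\lesssim\sum_{T\in\cT_\bullet}\eta_\bullet(T)\,e(T)^{1/2}.
\]
\end{proposition}

\begin{proof}
The bound $e(\cT_\bullet)\le E_\bullet^2$ is clear. Put $\mu^2:=\sum_{z\in\Gamma}\mu_z(\psi_\bullet)^2$.

{\bf Step~1 (efficiency):}
Since $u_\bullet\in\cG_\bullet$, minimality and \eqref{eq:lower} give $\rho_\bullet(w_\bullet)\le\rho_\bullet(u_\bullet)\lesssim E_\bullet$. Testing \eqref{eq:multiplier} with $\zeta_\bullet$ and using \eqref{eq:inverse}, we get $\norm{\nabla\zeta_\bullet}{\Omega}\lesssim\rho_\bullet(w_\bullet)$. Moreover, $\mu_z(\psi_\bullet)=\mu_z(\psi_\bullet-u_\bullet)$, so that \eqref{eq:mu} and Lemma~\ref{lem:trace} yield
\[
\mu\lesssim\norm{\psi_\bullet-u}{H^{1/2}(\Gamma)}+\norm{u-u_\bullet}{H^{1/2}(\Gamma)}\lesssim E_\bullet .
\]
The patches have bounded overlap, and hence $\eta_\bullet\lesssim E_\bullet$.

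{\bf Step~2 (particular solution):}
Define $X:=\sum_{T\in\cT_\bullet}\xi_\bullet(T)\,e(\cT_\bullet^2[T])^{1/2}$. The relation $T'\in\cT_\bullet^2[T]$ is symmetric and the patches have bounded cardinality, so that $X\lesssim\sum_T\eta_\bullet(T)e(T)^{1/2}$. It remains to prove $E_\bullet^2\lesssim X$. By \eqref{eq:sz}, \eqref{eq:lower}, and \eqref{eq:hat},
\begin{equation}\label{eq:local}
\tnorm{u-J_\bullet u}{T}^2+\rho_\bullet(J_\bullet u;T)^2+\sum_{z\in\overline T\cap\Gamma}\mu_z(u)^2\lesssim e(\cT_\bullet^2[T]).
\end{equation}
We use \eqref{eq:multiplier} with $v=w_\bullet-J_\bullet u$ and note that $\inner[\Omega]{\nabla\zeta_\bullet}{\nabla w_\bullet}=\inner[\Omega]{f}{\zeta_\bullet}=\inner[\Omega]{\nabla\zeta_\bullet}{\nabla u}$. This gives
\[
\rho_\bullet(w_\bullet)^2=\inner{\br_\bullet(w_\bullet)}{\br_\bullet(J_\bullet u)}+\inner[\Omega]{\nabla\zeta_\bullet}{\nabla(u-J_\bullet u)}\lesssim X ,
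\]
where the last step applies \eqref{eq:local} on each element. Since $\osc_\bullet(T)\le\rho_\bullet(w_\bullet;T)$, we also have $\osc_\bullet^2\lesssim X$.

{\bf Step~3 (boundary values):}
From $\mu_z(\psi_\bullet)\le\mu_z(u)+\mu_z(\psi_\bullet-u)$, together with \eqref{eq:local}, \eqref{eq:mu}, and Lemma~\ref{lem:trace}, we obtain $\mu^2\lesssim X+\mu\,\rho_\bullet(w_\bullet)$. Step~2 then shows $\mu^2\lesssim X$. Consequently,
\[
\norm{u-u_\bullet}{H^{1/2}(\Gamma)}\le\norm{u-\psi_\bullet}{H^{1/2}(\Gamma)}+\norm{\psi_\bullet-J_\bullet^\Gamma\psi_\bullet}{H^{1/2}(\Gamma)}\lesssim X^{1/2}.
\]

{\bf Step~4 (interior):}
Write $u-u_\bullet=v_0+v_1$ with $v_0\in H_0^1(\Omega)$ and $v_1$ harmonic. By Step~3, $\norm{v_1}{H^1(\Omega)}\lesssim X^{1/2}$. Since $J_\bullet v_0\in\cS_0^p(\cT_\bullet)$ and $u_\bullet\in\cG_\bullet$,
\[
\norm{\nabla v_0}{\Omega}^2=R_\bullet(u_\bullet;v_0-J_\bullet v_0)
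=R_\bullet(u_\bullet;u-J_\bullet u)-R_\bullet(u_\bullet;v_1-J_\bullet v_1)
\lesssim X+E_\bullet X^{1/2}.
\]
Here we used \eqref{eq:upper}, \eqref{eq:local}, \eqref{eq:sz}, and Step~1. With Friedrichs' inequality, we arrive at $E_\bullet^2\lesssim X+E_\bullet X^{1/2}$, and therefore $E_\bullet^2\lesssim X$.
\end{proof}

\subsection{A~priori error estimation}
Proposition~\ref{prop:apost} and the Cauchy--Schwarz inequality give $E_\bullet^2\lesssim\eta_\bullet\,e(\cT_\bullet)^{1/2}\lesssim E_\bullet\,e(\cT_\bullet)^{1/2}$. This proves the following result, in which neither an auxiliary function nor the exterior flux appears.

\begin{corollary}\label{cor:cea}
The estimator $\eta_\bullet$ is equivalent to $E_\bullet$, and
\begin{equation}\label{eq:cea}
\norm{u-u_\bullet}{H^1(\Omega)}\lesssim\min_{v\in\cS^p(\cT_\bullet)}\norm{\nabla(u-v)}{\Omega}+\osc_\bullet .
\end{equation}
\end{corollary}

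\begin{remark}\label{rem:fk}
If $\Gamma$ is connected, the method analyzed in \cite{GR24} violates \eqref{eq:cea} on every mesh and for every constant. That method computes the Galerkin approximation $u_{1,\bullet}$ of the Neumann solution $u_1$ with data $f$ and $\phi$. Its output has the trace
\[
u_{1,\bullet}+J_\bullet^\Gamma(K-1/2)(u_{1,\bullet}-g)=J_\bullet^\Gamma\big(u-(K+1/2)(u_1-u_{1,\bullet})\big).
\]
Fix a node $a\in\Gamma$, and take $f=0$ and $\phi=\partial_n\widetilde V\chi_a$ from the interior, so that $\nabla u_1=\nabla\widetilde V\chi_a$. As $K-1/2$ is invertible, we can choose $g$ with $(K-1/2)g=V\phi$, and then $u=0$. By \eqref{eq:green} and Galerkin orthogonality, the output has the value $-\norm{\nabla(u_1-u_{1,\bullet})}{\Omega}^2$ at $a$. This is not zero. Otherwise, $\widetilde V\chi_a$ would be a polynomial in $\Omega$, and hence in $\R^d\setminus\overline{\sigma_a}$ by analytic continuation, although its normal derivative jumps by $\chi_a$.
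\end{remark}

\section{Adaptive algorithm \& Instance optimality}\label{sec:adaptive}

\subsection{Adaptive algorithm}
We now consider an arbitrary discretization. All we assume is that each $\cT_\bullet\in\T$ comes with computable indicators $\eta_\bullet(T)\ge0$ and with a number $E_\bullet\ge0$, the error that we want to make small. We put $\eta_\bullet:=\eta_\bullet(\cT_\bullet)$.

\begin{algorithm}\label{alg}
\textbf{Input:} Mesh $\cT_0$ and a rule for thresholds $\tau_\ell>0$. All counters $c_0(T)$ are zero.\\
\textbf{Loop:} For $\ell=0,1,2,\dots$, do the following.
\begin{itemize}
\item[\rm(i)] {\bf SOLVE:} Compute the approximation on $\cT_\ell$.
\item[\rm(ii)] {\bf ESTIMATE:} Compute $\eta_\ell(T)$ for $T\in\cT_\ell$. Stop if $\eta_\ell=0$.
\item[\rm(iii)] {\bf MARK:} Put $\delta_\ell(T):=\min\{1,\eta_\ell(T)^2/\tau_\ell\}$ for $T\in\cT_\ell$, and $\delta_\ell(T):=0$ otherwise. Set
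\[
c_{\ell+1}:=c_\ell+\delta_\ell,\qquad\cM_\ell:=\{T\in\cT_\ell:c_{\ell+1}(T)\ge1\}.
\]
\item[\rm(iv)] {\bf REFINE:} Set $\cT_{\ell+1}:=\mathtt{refine}(\cT_\ell,\cM_\ell)$.
\end{itemize}
\textbf{Output:} The meshes $\cT_\ell$ with their approximations and estimators.
\end{algorithm}

Only the counters of the current elements have to be stored. We use two rules for the thresholds.

The \emph{bulk rule} with parameter $0\le\theta<1$ takes for $\tau_\ell$ the smallest of the numbers $\eta_\ell(T)^2$ that satisfies
\begin{equation}\label{eq:bulk}
\eta_\ell\big(\{T'\in\cT_\ell:\eta_\ell(T')^2>\tau_\ell\}\big)^2\le\theta\,\eta_\ell^2 .
\end{equation}
Since $\theta<1$, this number is positive. The choice $\theta=0$ gives \eqref{eq:rule}. All $T$ with $\eta_\ell(T)^2\ge\tau_\ell$ are marked, so that the D\"orfler criterion $\eta_\ell(\cM_\ell)^2>\theta\eta_\ell^2$ holds by minimality of $\tau_\ell$. In particular, $N_\ell\ge\ell$.

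The \emph{budget rule} with a nondecreasing sequence $b_\ell\ge1$ takes $\tau_\ell:=\eta_\ell^2/b_\ell$.

\subsection{Instance optimality}
For a fixed $k\in\N_0$ and any two meshes, let
\[
\cR_{\bullet,\star}:=\cT_\bullet^k[\cT_\bullet\cap\cB_\star].
\]
These are the elements of $\cT_\bullet$ near the region where $\cT_\star$ is finer. We suppose that, for all $\cT_\bullet,\cT_\star\in\T$,
\begin{align}
\eta_\bullet&\le\const{eff}E_\bullet,\tag{E}\label{E}\\
E_\bullet^2&\le\const{cmp}^2E_\star^2+\const{loc}^2\,\eta_\bullet(\cR_{\bullet,\star})^2 .\tag{R}\label{R}
\end{align}
Neither condition refers to a sequence of meshes or requires that anything decreases under refinement.

\begin{theorem}\label{thm:main}
Suppose \eqref{E} and \eqref{R}, and let $\kappa:=(\const{eff}\const{loc})^{-2}$. Run Algorithm~\ref{alg} with the bulk rule and $0\le\theta<\min\{1,\kappa\}$. Then, for all $\ell\ge1$ and $N\in\N_0$,
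\begin{equation}\label{eq:instance}
N_\ell\ge\frac{4\const{mesh}\const{nb}}{\kappa-\theta}\,N
\quad\Longrightarrow\quad
E_\ell\le\const{cmp}^2\Big(\frac{2\kappa}{\kappa-\theta}\Big)^{1/2}\min_{\cT_\star\in\T_N}E_\star .
\end{equation}
If the algorithm stops at step $\ell$, then $E_\ell\le\const{cmp}\inf_{\cT_\star\in\T}E_\star$.
\end{theorem}

The choice $\theta=0$ is always admissible. Taking the largest possible $N$ in \eqref{eq:instance} shows, in particular, that every algebraic rate of $\min_{\T_N}E_\star$ is attained.

Next, we recall the first three axioms of \cite{CFPP14}. They ask for numbers $d_{\bullet,\circ}\ge0$, usually the distance of the two discrete solutions, such that for every refinement $\cT_\circ$ of $\cT_\bullet$,
\begin{align}
|\eta_\circ(\cT_\bullet\cap\cT_\circ)-\eta_\bullet(\cT_\bullet\cap\cT_\circ)|&\le\const{stab}\,d_{\bullet,\circ},\tag{A1}\label{A1}\\
\eta_\circ(\cT_\circ\setminus\cT_\bullet)^2&\le q_{\rm red}\,\eta_\bullet(\cT_\bullet\setminus\cT_\circ)^2+\const{red}\,d_{\bullet,\circ}^2,\tag{A2}\label{A2}\\
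d_{\bullet,\circ}&\le\const{drel}\,\eta_\bullet\big(\cT_\bullet^k[\cT_\bullet\setminus\cT_\circ]\big).\tag{A3}\label{A3}
\end{align}
In \cite{CFPP14}, the set in \eqref{A3} may be any superset of $\cT_\bullet\setminus\cT_\circ$ of comparable cardinality. We require a patch, which is what the usual proofs provide.

\begin{corollary}\label{cor:axioms}
Suppose \eqref{A1}--\eqref{A3} with any $q_{\rm red}<\infty$. For $0\le\theta<(1+\const{stab}^2\const{drel}^2)^{-1}$, Algorithm~\ref{alg} with the bulk rule satisfies
\[
N_\ell\ge\const{opt}N\quad\Longrightarrow\quad\eta_\ell\le\const{opt}\min_{\cT_\star\in\T_N}\eta_\star
\qquad\text{for all }\ell,N\in\N_0 .
\]
The constant $\const{opt}$ depends only on $\theta$ and on the constants in \eqref{A1}--\eqref{A3}, {\rm(M2)}, and {\rm(M3)}.
\end{corollary}

\begin{remark}
The range of positive $\theta$ is the one of \cite{CFPP14}. If $\theta>0$, $q_{\rm red}<1$, and quasi-orthogonality happens to hold, then linear convergence \cite[Theorem~4.1]{CFPP14} is retained, because its proof only uses the D\"orfler criterion. The proof of Theorem~\ref{thm:main} also remains valid if all squares are replaced by another positive power, as is appropriate for errors in $W^{1,q}$.
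\end{remark}

\subsection{Number of solves}
The bulk rule only guarantees $\ell\le N_\ell$, and hence $\sum_{j\le\ell}\#\cT_j\le(N_\ell+1)\#\cT_\ell$. Under \eqref{A1}--\eqref{A3}, this quadratic bound cannot be improved by more than a logarithm (Proposition~\ref{prop:work}). The situation changes if the error has a local structure. Suppose that $e:\cF\to[0,\infty)$ satisfies $e(T')+e(T'')\le e(T)$ for the children $T',T''$ of each $T$, and that
\begin{equation}\tag{W}\label{W}
e(\cT_\bullet)\le E_\bullet^2\le\const{W}\sum_{T\in\cT_\bullet}\eta_\bullet(T)\,e(T)^{1/2}
\qquad\text{for all }\cT_\bullet\in\T .
\end{equation}
The function $e$ is not known to the algorithm, and it need not decrease strictly. Let $e_L:=\sum_{\gen T=L}e(T)$ be its value after $L$ uniform bisections.

\begin{theorem}\label{thm:fast}
Conditions \eqref{E} and \eqref{W} imply \eqref{R} with $k=0$. Moreover, there are $c,C>0$, depending only on $\const{eff}$ and $\const{W}$, such that Algorithm~\ref{alg} with the budget rule satisfies
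\begin{equation}\label{eq:fast}
E_\ell^2\le C\big(E_\star^2+e_L+L\exp(-cm/L)\,E_0^2\big)
\end{equation}
for all integers $1\le m\le\ell$ and $L\ge1$, and all $\cT_\star\in\T$ with $N_\star\le c\,m\,b_{\ell-m}$.

Suppose in addition that $e_L\le\const{reg}2^{-\sigma L}$ for some $\sigma>0$ and all $L$. Choose $b_\ell=\exp(\ell^{1/4})$ and put $B_\ell:=\ell^{3/4}\exp(\ell^{1/4})$. Then, for all $\ell\ge1$,
\begin{equation}\label{eq:fast2}
\begin{gathered}
N_\ell\le4\const{mesh}B_\ell,\qquad\ell\le(\log B_\ell)^4,\\
E_\ell\le C^{1/2}\min_{N_\star\le cB_\ell/8}E_\star+C'\exp\big(-c'(\log B_\ell)^{3/2}\big),
\end{gathered}
\end{equation}
where $c',C'>0$ also depend on $\sigma$, $\const{reg}$, and $E_0$.
\end{theorem}

If $\min_{\T_N}E_\star\lesssim N^{-s}$ for some $s>0$, then \eqref{eq:fast2} gives $E_\ell\lesssim B_\ell^{-s}$, while $\sum_{j\le\ell}\#\cT_j\lesssim B_\ell(\log B_\ell)^4$. All algebraic rates are therefore attained with respect to the number of elements, and up to logarithms with respect to the cumulative size of the meshes. We do not count the cost of linear algebra and quadrature separately.

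\subsection{Full-space transmission problems}
We begin with the method of Section~\ref{sec:hybrid}.

\begin{theorem}\label{thm:hybrid}
Let $f\in L^2(\Omega)$, $g\in H^{1/2}(\Gamma)$, and $\phi\in H^{-1/2}(\Gamma)$. Run Algorithm~\ref{alg} for the hybrid method with the indicators \eqref{eq:indicators}. There are $\theta_\star>0$ and $\const{opt}>0$, depending only on $\Omega$, $\cT_0$, and $p$, such that the bulk rule with $0\le\theta\le\theta_\star$ gives
\[
\norm{u-u_\ell}{H^1(\Omega)}+\osc_\ell
\le\const{opt}\min_{\cT_\star\in\T_N}\Big(\min_{v\in\cS^p(\cT_\star)}\norm{\nabla(u-v)}{\Omega}+\osc_\star\Big)
\]
whenever $N_\ell\ge\const{opt}N$. If $u\in H^{1+t}(\Omega)$ for some $t>0$, the budget rule with $b_\ell=\exp(\ell^{1/4})$ gives \eqref{eq:fast2} for the total error \eqref{eq:errors}. This regularity holds, for instance, if $g\in H^1(\Gamma)$ and $\phi\in L^2(\Gamma)$.
\end{theorem}

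\begin{proof}
The function $e$ from \eqref{eq:errors} satisfies $e(T')+e(T'')\le e(T)$, and Proposition~\ref{prop:apost} is precisely \eqref{E} and \eqref{W}. Theorems~\ref{thm:fast} and~\ref{thm:main} and Corollary~\ref{cor:cea} give the first claim. For $0<t<1$, the fractional Poincar\'e inequality yields $e(T)\lesssim h_T^{2t}|\nabla u|_{H^t(T)}^2+h_T^2\norm{f}{T}^2$. Hence $e_L\le\const{reg}2^{-2tL/d}$. Under the last assumption, $u\in H^{1+t}(\Omega)$ for all $t<1/2$ by the mapping properties of the potentials \cite{Cos88b}.
\end{proof}

For the classical couplings, we set
\[
\cH:=H^1(\Omega)\times H^{-1/2}(\Gamma),\qquad\cH_\bullet:=\cS^p(\cT_\bullet)\times\cP^{p-1}(\cT_\bullet|_\Gamma).
\]
Let $F:\cH\to\cH^*$ be Lipschitz continuous with $F(\bu)=0$. Suppose that, for each $\cT_\bullet\in\T$, there is $\bu_\bullet\in\cH_\bullet$ such that $F(\bu_\bullet)$ vanishes on $\cH_\bullet$, and that
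\begin{equation}\label{eq:stable}
\norm{\bv-\bw}{\cH}\le\const{S}\,\norm{F(\bv)-F(\bw)}{\cH_\bullet^*}\qquad\text{for all }\bv,\bw\in\cH_\bullet .
\end{equation}
These assumptions hold for every Lipschitz continuous and strongly monotone $F$. In particular, they cover \eqref{eq:problem} with $\nabla u$ replaced by the flux $A(\nabla u)$, where $A:\R^d\to\R^d$ is Lipschitz continuous and strongly monotone with constant $\alpha$. Indeed, let $\diam\Omega<1$ if $d=2$. By \cite{AFF+13}, the symmetric coupling for $\alpha>0$, and the Johnson--N\'ed\'elec and Bielak--MacCamy couplings for $\alpha>1/4$, become strongly monotone after adding a rank-one term. This term changes neither the solutions nor their residuals. The law $A$ need not be differentiable or have a potential.

Write the residual as $F(\bu_\bullet)=(r_\bullet,s_\bullet)\in H^1(\Omega)^*\times H^{1/2}(\Gamma)$. For a vertex $z$, let $\norm{r_\bullet}{z}$ be the norm of $r_\bullet$ on the subspace of functions in $H^1(\Omega)$ that vanish outside $\omega_z$. We use the indicators
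\begin{equation}\label{eq:ind2}
\eta_\bullet(T)^2:=\sum_{z\in\overline T}\norm{r_\bullet}{z}^2+\sum_{z\in\overline T\cap\Gamma}\norm{\beta_zs_\bullet}{H^{1/2}(\Gamma)}^2 .
\end{equation}
Local dual norms of this kind appear in \cite{CDN12}. Their evaluation depends on how the data are given. Any quantities that are elementwise equivalent to \eqref{eq:ind2} may be used instead, since this only changes the constants in \eqref{E} and \eqref{R}.

\begin{theorem}\label{thm:coupling}
There are $\theta_\star>0$ and $\const{opt}>0$, depending only on $\Omega$, $\cT_0$, $p$, $\const{S}$, and the Lipschitz constant of $F$, such that Algorithm~\ref{alg} with the indicators \eqref{eq:ind2} and the bulk rule with $0\le\theta\le\theta_\star$ satisfies
\[
N_\ell\ge\const{opt}N\quad\Longrightarrow\quad
\norm{\bu-\bu_\ell}{\cH}\le\const{opt}\min_{\cT_\star\in\T_N}\ \min_{\bv\in\cH_\star}\norm{\bu-\bv}{\cH}.
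\]
\end{theorem}

\section{Proofs of the optimality results}\label{sec:proofs}

\subsection{Counting lemma}
The next lemma holds for arbitrary indicators and thresholds.

\begin{lemma}\label{lem:count}
For every finite set $\cU\subset\cF$ and every $\ell$, Algorithm~\ref{alg} satisfies
\begin{equation}\label{eq:count}
\sum_{j<\ell}\delta_j(\cU)\le2\,\#\cU
\qquad\text{and}\qquad
N_\ell\le\const{mesh}\sum_{j<\ell}\frac{\eta_j^2}{\tau_j}.
\end{equation}
\end{lemma}

\begin{proof}
An element whose counter reaches $1$ is bisected in the same step and belongs to no later mesh. Hence $c_j(T)<1$ for $T\in\cT_j$. As $\delta_j\le1$, all counters stay below $2$, which is the first estimate. The sets $\cM_j$ are pairwise disjoint, and $c_\ell\ge1$ on $\bigcup_{j<\ell}\cM_j$. Therefore,
\[
\sum_{j<\ell}\#\cM_j\le\sum_{T\in\cF}c_\ell(T)=\sum_{j<\ell}\delta_j(\cT_j)\le\sum_{j<\ell}\frac{\eta_j^2}{\tau_j},
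\]
and (M2) gives the second estimate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
If $\eta_\ell=0$, the last claim is \eqref{R}. Now let $\ell\ge1$ and $\cT_\star\in\T_N$ with $N$ as in \eqref{eq:instance}.

{\bf Step~1:}
Let $\cU$ be the union of the patches $\cT_\bullet^k[T]$ over all $T\in\cB_\star$ and all $\cT_\bullet\in\T$ containing $T$. By (M3), $\#\cU\le\const{nb}N$. This one set contains $\cR_{j,\star}$ for every $j$.

{\bf Step~2:}
For $j<\ell$, put $\pi_j:=\eta_j(\cR_{j,\star})^2/\eta_j^2$. If $\eta_j(T)^2\le\tau_j$, then $\delta_j(T)=\eta_j(T)^2/\tau_j$. By \eqref{eq:bulk}, the other elements contribute at most $\theta\eta_j^2$ to the squared estimator. Hence
\[
\delta_j(\cU)\ge\delta_j(\cR_{j,\star})\ge(\pi_j-\theta)\,\frac{\eta_j^2}{\tau_j}.
\]
We sum over $j<\ell$ and apply both estimates in \eqref{eq:count}. The mean of $\pi_j-\theta$ with the weights $\eta_j^2/\tau_j$ is then at most $2\const{mesh}\const{nb}N/N_\ell\le(\kappa-\theta)/2$. So there is an index $j<\ell$ with $\pi_j\le(\kappa+\theta)/2$.

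{\bf Step~3:}
For this $j$, conditions \eqref{R} and \eqref{E} give
\[
E_j^2\le\const{cmp}^2E_\star^2+\frac{\pi_j}{\kappa}E_j^2,
\qquad\text{and thus}\qquad
E_j^2\le\const{cmp}^2\,\frac{2\kappa}{\kappa-\theta}\,E_\star^2 .
\]
Since $\cT_\ell$ refines $\cT_j$, the set $\cR_{\ell,j}$ is empty, and \eqref{R} yields $E_\ell\le\const{cmp}E_j$. This proves \eqref{eq:instance}.\hfill$\square$

\subsection{Proof of Corollary~\ref{cor:axioms}}
Take $E_\bullet:=\eta_\bullet$, so that $\const{eff}=1$. For any refinement $\cT_\circ$ of $\cT_\bullet$, the axioms give
\[
\eta_\circ^2\le\max\{2,q_{\rm red}\}\,\eta_\bullet^2+(2\const{stab}^2+\const{red})\,d_{\bullet,\circ}^2\le\const{mon}^2\eta_\bullet^2
\]
with $\const{mon}^2:=\max\{2,q_{\rm red}\}+(2\const{stab}^2+\const{red})\const{drel}^2$. Now let $\cT_\circ$ be the overlay of $\cT_\bullet$ and $\cT_\star$. By (M1), the set in \eqref{A3} is $\cR_{\bullet,\star}$. For $\varepsilon>0$, axioms \eqref{A1} and \eqref{A3} and Young's inequality show that
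\begin{align*}
\eta_\bullet^2&=\eta_\bullet(\cT_\bullet\setminus\cT_\circ)^2+\eta_\bullet(\cT_\bullet\cap\cT_\circ)^2\\
&\le(1+\varepsilon^{-1})\const{mon}^2\eta_\star^2+\big(1+(1+\varepsilon)\const{stab}^2\const{drel}^2\big)\,\eta_\bullet(\cR_{\bullet,\star})^2 .
\end{align*}
This is \eqref{R}, and $\theta<\kappa$ if $\varepsilon$ is small. Theorem~\ref{thm:main} applies for $\ell\ge1$. For $\ell=0$, only $N=0$ occurs, and the claim is trivial.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:fast}}
We repeatedly use that the sum of $e$ over disjoint descendants of $T$ is at most $e(T)$.

{\bf Step~1:}
Let $\cU\subseteq\cT_\bullet$. We split the sum in \eqref{W} and apply the Cauchy--Schwarz inequality to both parts. With $e(\cU)\le E_\bullet^2$ and \eqref{E}, we obtain
\begin{equation}\label{eq:split}
E_\bullet^2\le C_1\big(\eta_\bullet(\cU)^2+e(\cT_\bullet\setminus\cU)\big),\qquad
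C_1:=2\const{W}^2\max\{1,\const{eff}^2\}.
\end{equation}
Every element of $\cT_\bullet\setminus\cB_\star$ is contained in an element of $\cT_\star$, so that $e(\cT_\bullet\setminus\cB_\star)\le e(\cT_\star)\le E_\star^2$. The choice $\cU=\cT_\bullet\cap\cB_\star$ thus gives \eqref{R} with $k=0$. The choice $\cU=\emptyset$ gives
\begin{equation}\label{eq:mono}
E_\ell^2\le C_1e(\cT_\ell)\le C_1e(\cT_j)\le C_1E_j^2\qquad\text{for }j\le\ell .
\end{equation}

{\bf Step~2:}
Let $\cB:=\{T\in\cB_\star:\gen T<L\}$ and $D^2:=E_\star^2+e_L$. An element outside $\cB$ lies in an element of $\cT_\star$ or in a simplex of generation $L$. Hence $e(\cT_j\setminus\cB)\le D^2$ for all $j$. Split $\cT_j\cap\cB$ into the set $\cA_j$ of elements with $\eta_j(T)^2\ge\tau_j$ and the remainder $\cU_j$. Then $\cA_j\subseteq\cM_j$, and
\[
\eta_j(\cU_j)^2=\tau_j\,\delta_j(\cU_j)\le\const{eff}^2E_j^2\,\delta_j(\cB)/b_j .
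\]
Put $\varepsilon:=(2C_1\const{eff}^2)^{-1}$. We call an index $j$ with $\ell-m\le j<\ell$ \emph{regular} if $\delta_j(\cB)\le\varepsilon b_j$. By \eqref{eq:count}, at most $2N_\star/(\varepsilon b_{\ell-m})$ of these $m$ indices are not regular. If $c\le\varepsilon/4$, at least $m/2$ indices are therefore regular. For each of them, \eqref{eq:split} with $\cU=\cU_j$ yields
\begin{equation}\label{eq:regular}
E_j^2\le2C_1\big(D^2+e(\cA_j)\big).
\end{equation}
If $e(\cA_j)\le D^2$ for some regular $j$, then \eqref{eq:fast} follows from \eqref{eq:regular} and \eqref{eq:mono}. We may thus assume that $e(\cT_j)\le E_j^2\le4C_1e(\cA_j)$ for all regular $j$.

{\bf Step~3:}
Consider the potential
\[
\Phi_j:=\sum_{T\in\cT_j\cap\cB}(L-\gen T)\,e(T),\qquad\text{for which}\quad e(\cT_j\cap\cB)\le\Phi_j\le L\,e(\cT_j).
\]
Elements outside $\cB$ have no descendants in $\cB$. If $T\in\cT_j\cap\cB$ is refined, its descendants contribute at most $(L-\gen T-1)e(T)$ to $\Phi_{j+1}$. Hence $\Phi_{j+1}\le\Phi_j-e(\cA_j)$ for every $j$. For regular $j$, this gives $\Phi_{j+1}\le(1-(4C_1L)^{-1})\Phi_j$. It follows that
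\[
\Phi_\ell\le\exp\big(-m/(8C_1L)\big)\,L\,E_0^2 .
\]
Since $E_\ell^2\le C_1e(\cT_\ell)\le C_1(D^2+\Phi_\ell)$, we obtain \eqref{eq:fast} with $c:=\min\{\varepsilon/4,(8C_1)^{-1}\}$.

{\bf Step~4:}
Let $b_j=\exp(j^{1/4})$. By \eqref{eq:count},
\[
N_\ell\le\const{mesh}\sum_{j<\ell}b_j\le\const{mesh}\int_0^\ell\exp(t^{1/4})\,{\rm d}t\le4\const{mesh}B_\ell .
\]
Moreover, $\ell^{1/4}\le\log B_\ell\le4\ell^{1/4}$. Choose $m=\lceil\ell^{3/4}\rceil$ and $L=\lceil\ell^{3/8}\rceil$. Then $\ell^{1/4}-(\ell-m)^{1/4}\le m\ell^{-3/4}\le2$, so that $m\,b_{\ell-m}\ge\exp(-2)B_\ell\ge B_\ell/8$. Both $L$ and $m/L$ are comparable to $(\log B_\ell)^{3/2}$. Hence \eqref{eq:fast} implies \eqref{eq:fast2}.\hfill$\square$

\subsection{Proof of Theorem~\ref{thm:coupling}}
Put $E_\bullet:=\norm{\bu-\bu_\bullet}{\cH}$. Stability \eqref{eq:stable} and Lipschitz continuity give $\norm{\bv-\bu_\star}{\cH}\lesssim\norm{F(\bv)}{\cH^*}\lesssim\norm{\bu-\bv}{\cH}$ for all $\bv\in\cH_\star$. So $E_\star$ is equivalent to the best approximation error, and it suffices to verify \eqref{E} and \eqref{R}. We use $k=1$.

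{\bf Step~1 (efficiency):}
Let $v_z$ be the Riesz representative of $r_\bullet$ in the subspace that defines $\norm{r_\bullet}{z}$. At most $d+1$ of these functions are nonzero on any element. Thus
\[
\sum_z\norm{r_\bullet}{z}^2=r_\bullet\Big(\sum_zv_z\Big)\le\norm{r_\bullet}{H^1(\Omega)^*}\Big((d+1)\sum_z\norm{r_\bullet}{z}^2\Big)^{1/2}.
\]
Next, let $y$ be the harmonic extension of $s_\bullet$. The Galerkin equations show that $s_\bullet$ has mean zero on each boundary face. For $z\in\Gamma$, the patch $\omega_z$ contains such a face, and its elements are connected through common faces. Poincar\'e's inequality therefore gives $\sum_{T\subseteq\omega_z}\tnorm{y}{T}^2\lesssim\norm{\nabla y}{\omega_z}^2$. By \eqref{eq:hat},
\[
\sum_{z\in\Gamma}\norm{\beta_zs_\bullet}{H^{1/2}(\Gamma)}^2\lesssim\norm{\nabla y}{\Omega}^2\lesssim\norm{s_\bullet}{H^{1/2}(\Gamma)}^2 .
\]
Altogether, $\eta_\bullet\lesssim\norm{F(\bu_\bullet)}{\cH^*}\lesssim E_\bullet$.

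{\bf Step~2 (comparison):}
Let $\cT_\circ$ be the overlay of $\cT_\bullet$ and $\cT_\star$. Put $\cQ:=\cT_\bullet\setminus\cT_\circ$ and $\cR:=\cT_\bullet[\cQ]=\cR_{\bullet,\star}$. Stability on $\cT_\circ$ gives
\[
E_\bullet\le E_\star+\norm{\bu_\star-\bu_\bullet}{\cH}\lesssim E_\star+\norm{F(\bu_\bullet)}{\cH_\circ^*}.
\]
To prove \eqref{R}, it remains to show, for all $(v,\chi)\in\cH_\circ$, that
\begin{equation}\label{eq:localized}
|r_\bullet(v)|\lesssim\eta_\bullet(\cR)\norm{v}{H^1(\Omega)}
\qquad\text{and}\qquad
|\inner[\Gamma]{\chi}{s_\bullet}|\lesssim\eta_\bullet(\cR)\norm{\chi}{H^{-1/2}(\Gamma)}.
\end{equation}

{\bf Step~3 (volume residual):}
By Lemma~\ref{lem:sz}, $y:=v-J_\bullet v$ vanishes on all elements outside $\cR$. Hence $r_\bullet(v)=r_\bullet(y)=\sum_zr_\bullet(\beta_zy)$, where only vertices of elements of $\cR$ contribute. By \eqref{eq:hat} and \eqref{eq:sz}, $\sum_z\norm{\beta_zy}{H^1(\Omega)}^2\lesssim\norm{\nabla v}{\Omega}^2$. The first estimate in \eqref{eq:localized} follows.

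{\bf Step~4 (boundary residual):}
Let $\beta$ be the sum of the $\beta_z$ over the boundary vertices of elements of $\cQ$. Then $\beta=1$ on the boundary faces of these elements. On each other face $S\in\cT_\bullet|_\Gamma$, the function $\chi$ is a polynomial of degree at most $p-1$, so that $\inner[S]{\chi}{s_\bullet}=0$. Consequently,
\[
\inner[\Gamma]{\chi}{s_\bullet}=\inner[\Gamma]{\chi}{\beta s_\bullet}-\sum_S\inner[S]{\chi}{\beta s_\bullet},
\]
where $S$ runs over the boundary faces of the elements of $\cR\setminus\cQ$. By \eqref{eq:sum}, the first term is $\lesssim\eta_\bullet(\cQ)\norm{\chi}{H^{-1/2}(\Gamma)}$. Let $h_S:=\diam S$, and let $T$ be the element with face $S$. Since $s_\bullet$ has mean zero on $S$,
\[
h_S^{-1}\norm{s_\bullet}{S}^2\lesssim|s_\bullet|_{1/2,S}^2\lesssim\sum_{z\in\overline S}|\beta_zs_\bullet|_{1/2,S}^2\le\eta_\bullet(T)^2 .
\]
The faces $S$ in the sum also belong to $\cT_\circ|_\Gamma$. The inverse estimate $\sum_{S\in\cT_\circ|_\Gamma}h_S\norm{\chi}{S}^2\lesssim\norm{\chi}{H^{-1/2}(\Gamma)}^2$ holds on shape-regular meshes; see \cite{GHS05}, or test $\chi$ with face bubble functions. With $0\le\beta\le1$ and the Cauchy--Schwarz inequality, we obtain the second estimate in \eqref{eq:localized}.\hfill$\square$

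\section{Counterexamples}\label{sec:examples}

We now show that the change of the marking step and the additional condition \eqref{W} both serve a purpose. As in \cite{DK20}, we test the axioms on bisections of an interval. There, (M1)--(M3) hold with $k=0$ and $\const{mesh}=\const{nb}=1$.

In both examples, $u_\bullet$ is a piecewise constant, quasi-optimal approximation of $u$ in $L^2$, and $\|\cdot\|$ is the $L^2$-norm. The indicators are the exact local errors $\eta_\bullet(T)=\norm{u-u_\bullet}{T}$, and $d_{\bullet,\circ}=\|u_\circ-u_\bullet\|$. Thus \eqref{A1} holds with $\const{stab}=1$. For an interval $P$, let $\nu_P:=|P|^{-1/2}\mathbf 1_P$.

\subsection{D\"orfler marking}

\begin{proposition}\label{prop:doerfler}
For every $\theta_0<1$, there is a discretization that satisfies \eqref{A1}--\eqref{A3} with $q_{\rm red}=1/4$, converges under uniform refinement, and has the following property. For every $0<\theta\le\theta_0$, the standard loop that marks the largest indicators until the D\"orfler criterion holds never reduces the error.
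\end{proposition}

\begin{proof}
Let $\cT_0=\{(0,1),(1,2)\}$, and let $u(x)=x$ on $(0,1)$ and $u=0$ on $(1,2)$. Let $\Pi_\bullet$ be the $L^2$-projection onto the piecewise constants, $a_\bullet:=\|u-\Pi_\bullet u\|$, and $P_\bullet$ the rightmost element. Choose $M\ge2$ with $M^2/(1+M^2)\ge\theta_0$, and define
\[
u_\bullet:=\Pi_\bullet u+Ma_\bullet\nu_{P_\bullet}.
\]
Then $\eta_\bullet^2=(1+M^2)a_\bullet^2$ and $\eta_\bullet(P_\bullet)^2=M^2a_\bullet^2$.

On $(0,1)$, we have $\eta_\bullet(T)^2=|T|^3/12$, which gives the reduction factor $1/4$. If $P_\bullet$ is refined, then $u_\circ$ vanishes on at least half of $P_\bullet$, so that $\eta_\circ(P_\circ)^2\le M^2a_\bullet^2\le2d_{\bullet,\circ}^2$. This proves \eqref{A2}. Furthermore,
\[
d_{\bullet,\circ}^2=(a_\bullet^2-a_\circ^2)+M^2\|a_\circ\nu_{P_\circ}-a_\bullet\nu_{P_\bullet}\|^2 .
\]
The first term is bounded by the squared indicators of the refined elements in $(0,1)$. The second term is at most $M^2(a_\bullet^2-a_\circ^2)$ if $P_\circ=P_\bullet$, and at most $4\eta_\bullet(P_\bullet)^2$ otherwise. So \eqref{A3} holds with $\const{drel}^2=1+M^2$.

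The element $P_\ell$ has the largest indicator and satisfies the D\"orfler criterion by itself. Hence $(0,1)$ is never refined, and $\eta_\ell=\eta_0$ for all $\ell$.
\end{proof}

By Corollary~\ref{cor:axioms}, the rule \eqref{eq:rule} is instance optimal for this example.

\subsection{Cumulative work}
Consider any deterministic algorithm that learns about the problem only by evaluating $u_\bullet$ and the indicators on meshes of its choice. The meshes need not be nested, and the output mesh counts as an evaluation. We call the sum of their cardinalities the \emph{work}.

\begin{proposition}\label{prop:work}
For every $n\ge2$, there is a family of problems that satisfy \eqref{A1}--\eqref{A3} with absolute constants and $q_{\rm red}=0$, and that have the following properties. The error is $0$ or $\sqrt2$ on every mesh, and it vanishes on some mesh in $\T_n$. Every algorithm needs work at least $n^2/(8\log_2n)$ to reach error $0$ for some member of the family.
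\end{proposition}

\begin{proof}
Let $\cT_0=\{(0,1)\}$. For a dyadic interval $I$ of generation $n-1$, let $u$ be the $L^2$-normalized Haar function on $I$. If $I\in\cB_\bullet$, put $u_\bullet:=u$; this can be achieved with $n$ bisections. Otherwise, put $u_\bullet:=\nu_{P_\bullet}$, where $P_\bullet\in\cT_\bullet$ contains $I$. In that case, $\eta_\bullet(P_\bullet)=\sqrt2$ is the only nonzero indicator. If $P_\bullet$ is not refined, then $u_\circ=u_\bullet$. If it is refined, then $d_{\bullet,\circ}\le2$, and either $\eta_\circ=0$ or $d_{\bullet,\circ}^2\ge1/2$. This proves \eqref{A2} and \eqref{A3}.

We choose $I$ in response to the algorithm. Let $Q_0:=(0,1)$, and let the $j$-th mesh have $m_j$ elements. If one of them contains $Q_{j-1}$, put $Q_j:=Q_{j-1}$. Otherwise, let $Q_j$ be a largest element inside $Q_{j-1}$. With $\gamma_j:=\gen Q_j$, we have $\gamma_j-\gamma_{j-1}\le\log_2m_j$. Also, $m_j>\gamma_j$ whenever $\gamma_j>\gamma_{j-1}$. As long as $\gamma_j<n$, all $I\subseteq Q_j$ produce the same results in the first $j$ evaluations, each with error $\sqrt2$. So, for a suitable $I$, the algorithm does not succeed before the first $j$ with $\gamma_j\ge n$.

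If the work up to and including that evaluation is at least $n^2$, we are done. Otherwise, each step raises $\gamma_j$ by at most $2\log_2n$. At least $n/(4\log_2n)$ steps then satisfy both $\gamma_j>\gamma_{j-1}$ and $\gamma_j\ge n/2$, and each of them costs at least $n/2$.
\end{proof}

\end{document}
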